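\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\HH{\mathbb{H}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\one{\mathbf{1}}
\def\e{\epsilon}
\def\half{\tfrac12}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Unitary modules of type $B$ Hecke algebras]{Reducibility and unitarity for graded Hecke algebras of type $B$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Atobe and M\'\i nguez recently classified the unitary representations of good parity of the split $p$-adic groups $SO(2n+1)$ and $Sp(2n)$. We characterize the whole unitary dual of the graded Hecke algebra of type $B$, for an arbitrary real ratio of the labels. An irreducible module $\pi$ with real central character is unitary if and only if the reducibility points of the modules induced from $\pi$ and a Speh module satisfy three conditions. Finitely many Speh modules suffice, and the conditions can be read off from composition series.
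\end{abstract}

\maketitle
\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

Let $\HH_n$ be the graded Hecke algebra of type $B_n$, with label $1$ on the long roots and an arbitrary real label $m$ on the short roots (see \ref{def}). In this article we determine which irreducible $\HH_n$-modules are unitary. We work throughout with real central characters. The general case reduces to this one, and the types $C$ and $D$ reduce to type $B$ (see \ref{groups}).

Our starting point is the work of Slooten \cite{Sl}, who decomposed the modules which are unitarily induced from discrete series. The basic case is $u\rtimes\pi$, where $u$ is a Steinberg module of type $A$ and $\pi$ is a discrete series module of type $B$. We let $\pi$ be any irreducible module. We replace $u$ by the Speh module $u_k$ attached to a pair $k=(a,b)$ of positive integers, twisted by a real number $s$. We call $(k,s)$ a \emph{reducibility point} of $\pi$ if $0\le s<\half$ and $u_k(s)\rtimes\pi$ is reducible.

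We prove (Theorem \ref{main}) that $\pi$ is unitary if and only if each of its reducibility points $(k,s)$ is
\begin{itemize}
\item \emph{removable}: it is not a reducibility point of any composition factor of $u_k(s)\rtimes\pi$;
\item \emph{isolated}: $s+t\ge\half$ for every reducibility point $(l,t)$ of $\pi$ with $l=(a\pm1,b)$ or $l=(a,b\pm1)$;
\item \emph{even}: the intertwining operator of $u_k(z)\rtimes\pi$ degenerates an even number of times, counted with multiplicity, for $s<z<1-s$.
\end{itemize}
If the coordinates of the central character lie in $[-\nu,\nu]$, only the points with $a+b\le2\nu+2$ have to be tested. All three conditions depend only on composition series (Proposition \ref{steps}).

For $GL(n)$ the unitary dual is due to Tadi\'c \cite{Ta1}. For split classical $p$-adic groups, the known parts include the spherical representations \cite{Ba,MT}, the generic ones \cite{LMT} and those of small corank \cite{Ta4,LLW}. Atobe and M\'\i nguez \cite{AM} proved that a representation of good parity is unitary exactly when it is of Arthur type. In our terms, good parity means that $2m\in\Z$ and that the central character has coordinates in $m+\Z$. Representations of purely bad parity are studied by Lo \cite{Lo}. The complementary series attached to representations of Arthur type were determined in \cite{HJLLZ}. Our theorem makes no such restriction on the module or on $m$, and its proof uses neither Arthur packets nor geometry. It is a criterion, and we do not turn it into a closed list of Langlands parameters.

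Several ideas are borrowed. Multiplying by a unitary module and passing to ends of complementary series goes back to Tadi\'c, and the semisimplicity of $u_k\rtimes\pi$ is the test for unitarity in \cite{AM}. Proposition \ref{crit} adapts an argument of Kang, Kashiwara, Kim and Oh \cite{KKKO}, and Proposition \ref{two} was suggested by a property of the root modules of \cite{KKOP}. The functor in \ref{SW} is a variant of Drinfeld's \cite{Dr}, and Lemma \ref{cross} is the crossing symmetry of Yang's $R$-matrix. Lemma \ref{laurent} is a form of the Laurent phenomenon for the cluster of Kirillov--Reshetikhin modules \cite{HL}.

The paper is organized as follows. Section 2 recalls the graded Hecke algebra, the Speh modules and the relation with $p$-adic groups. In section 3 we realize the intertwining operators on tensor products of vector spaces. Section 4 describes how reducibility points behave under induction. In section 5 we prove the theorem, and we return to the induced discrete series of \cite{Sl}.

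\section{The graded Hecke algebra}

\subsection{Definition}\label{def}
Let $W_n$ be the group of signed permutations of $x_1,\dots,x_n$, with simple roots $x_1-x_2,\dots,x_{n-1}-x_n,x_n$. Fix $m\in\R$. Put $m_\alpha=1$ if $\alpha$ is long and $m_\alpha=m$ if $\alpha$ is short. The algebra $\HH_n=\C[W_n]\otimes\C[x_1,\dots,x_n]$ of \cite{Lu} has the cross relations
\[ x\,s_\alpha-s_\alpha\,s_\alpha(x)=m_\alpha\langle x,\check\alpha\rangle\qquad(x\text{ linear},\ \alpha\text{ simple}).\]
The algebra $\A_d=\C[S_d]\otimes\C[x_1,\dots,x_d]$ of type $A$ is defined in the same way. The \emph{exponents} of a module are the eigenvalues of the $x_i$. All our modules are finite dimensional and have real exponents.

We write $A\times B$ for induction from $\A_d\otimes\A_{d'}$ to $\A_{d+d'}$, and $A\rtimes\pi$ for induction from $\A_d\otimes\HH_n$ to $\HH_{d+n}$. The twist of $A$ by $x_i\mapsto x_i+z$ is $A(z)$. Its twist by $x_i\mapsto-x_{d+1-i}$, $s_i\mapsto s_{d-i}$ is $A^\vee$. In the Grothendieck groups,
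\[ [A\times B]=[B\times A],\qquad [A\rtimes\pi]=[A^\vee\rtimes\pi].\]
We denote by $\langle y\rangle$ the $\A_1$-module on which $x_1=y$, and by $\one$ the irreducible module of $\HH_0=\C$. Every irreducible $\A_d$-module is a quotient of some $\langle y_1\rangle\times\dots\times\langle y_d\rangle$, and similarly for $\HH_n$. By a \emph{factor} of a module we mean a composition factor.

\subsection{Unitary modules}
The elements $\tilde x=x-\half\sum_{\alpha>0}m_\alpha\langle x,\check\alpha\rangle s_\alpha$ satisfy $w\tilde xw^{-1}=\widetilde{w(x)}$. The $*$-operation of $\HH_n$, and likewise of $\A_d$, is given by $w^*=w^{-1}$ and $\tilde x_i^*=-\tilde x_i$. We write $\pi^h$ for the Hermitian dual of $\pi$. We use three standard facts, see \cite{BM1,BM2}.
\begin{itemize}
\item[(H1)] The pairing of $A\rtimes\pi$ with $A^h\rtimes\pi^h$ which they have as induced representations of the Weyl group is invariant. The same holds for $\times$. So if $A$ is unitary, the induced form on $A\rtimes\pi$ is definite exactly when the form on $\pi$ is.
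\item[(H2)] Every irreducible $\HH_n$-module with real exponents is Hermitian. This follows from the Langlands classification \cite{Ev,So}, since $-1\in W_n$.
\item[(H3)] In a connected continuous family of irreducible Hermitian modules, all members are unitary or none is. All factors of a limit of unitary modules are unitary.
\end{itemize}

\subsection{Speh modules}
Let $k=(a,b)\in\Z_{>0}^2$. The \emph{Speh module} $u_k=u_{a,b}$ is the irreducible representation of $S_{ab}$ whose diagram has $a$ rows and $b$ columns, with
\begin{equation}\label{speh}
x_i=\half\Big(\sum_{j>i}(ij)-\sum_{j<i}(ij)\Big).
\end{equation}
On the seminormal basis vector of a standard tableau, $x_i$ acts by $\frac{b-a}2$ minus the content of the box containing $i$. So the exponents run in steps of one from $1-\frac{a+b}2$ to $\frac{a+b}2-1$. The module $u_k$ is unitary, and the longest permutation identifies $u_k^\vee$ with $u_k$. The $u_{a,1}$ are the Steinberg modules. If $a=0$ or $b=0$, the symbol $u_{a,b}$ is to be omitted from products. The \emph{neighbours} of $k$ are those of the pairs $(a\pm1,b)$, $(a,b\pm1)$ which lie in $\Z_{>0}^2$.

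\subsubsection{Tadi\'c's results}
We need the following facts from \cite{Ta1,Ta2,Ta3,LM}. They are stated there for $p$-adic $GL(n)$, and pass to $\A_d$ by \cite{Lu,BM1,BM2}.
\begin{itemize}
\item[(S1)] $u_{a,b}(x)\times u_{a',b'}(y)$ is irreducible unless $|x-y|-\half(|a-a'|+|b-b'|)$ is a positive integer.
\item[(S2)] $[u_{a,b}(t)]=\det\big([u_{a+i-j,1}(t+\frac{b+1-i-j}2)]\big)_{1\le i,j\le b}$, where $[u_{0,1}]=1$ and $[u_{a',1}]=0$ for $a'<0$.
\item[(S3)] $u_{a,b}(\half)\times u_{a,b}(-\half)$ has the two factors $u_{a+1,b}\times u_{a-1,b}$ and $u_{a,b+1}\times u_{a,b-1}$.
\item[(S4)] $u_k(-s)\times u_k(s)$ is unitary for $0\le s<\half$, and is not unitary for $\half<s<1$.
\end{itemize}
By a \emph{point} we mean a pair $p=(k,s)$ with $0\le s<\half$. We say that $p$ lies \emph{over} $k$, and we attach to it the unitary module
\[ U_p=u_k\quad(s=0),\qquad U_p=u_k(-s)\times u_k(s)\quad(s>0).\]

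\subsubsection{Two lemmas}
For $p$-adic groups, the first lemma is contained in \cite{LT}.

\begin{lemma}\label{base}
If neither $m$ nor $-m$ is an exponent of $u_k(z)$, then $u_k(z)\rtimes\one$ is irreducible.
\end{lemma}

\begin{proof}
Let $d=ab$ and let $t_1,\dots,t_d\in W_d$ be the sign changes. Let $e_i$ be the idempotent in their group algebra on which $t_j=1$ for $j\le i$ and $t_j=-1$ for $j>i$. On $1\otimes u_k(z)$, the element $\tilde x_i\in\HH_d$ acts as $z-mt_i-\half\sum_{j\ne i}t_it_j\,(ij)$. With $x_i$ acting on $v\in u_k$ by \eqref{speh}, this gives
\[ \tilde x_i(e_i\otimes v)=e_{i-1}\otimes(z+m-x_i)v,\qquad \tilde x_i(e_{i-1}\otimes v)=e_i\otimes(z-m+x_i)v.\]
The module is multiplicity free under $W_d$, with one constituent for each diagram $\lambda$ inside the rectangle. This constituent is generated by $e_{|\lambda|}\otimes v$, where $v$ belongs to any tableau whose first $|\lambda|$ entries fill $\lambda$. By assumption the operators $z\pm(m-x_i)$ are invertible. So a submodule which contains the constituent of $\lambda$ contains that of every diagram differing from $\lambda$ by one box.
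\end{proof}

\begin{lemma}\label{laurent}
Let $\pi$ be an irreducible $\HH_n$-module with exponents in $[-\nu,\nu]$, and let $\Sigma=\{(a,b)\mid a+b\le2\nu+2\}$. There is a product $U$ of modules $U_p$, with $p$ over $\Sigma$, such that every factor of $U\rtimes\pi$ is a factor of a module
\begin{equation}\label{monomial}
u_{k_1}(t_1)\times\dots\times u_{k_r}(t_r)\rtimes\one,\qquad k_i\in\Sigma,\quad|t_i|\le\half.
\end{equation}
\end{lemma}

\begin{proof}
The Grothendieck ring of type $A$ is a polynomial ring. In its fraction field, let $L$ be the subring generated by the $[u_k(t)]$ with $k\in\Sigma$, $|t|\le\half$, and by the inverses of those with $|t|<\half$. We claim that $L$ contains every $[u_{a,1}(c)]$ with exponents in $[-\nu,\nu]$. We use induction on $|c|$ within a coset of $\half\Z$. The claim is clear for $|c|\le\half$, and by symmetry we may assume $c>\half$.

Write $c=t+\frac{b-1}2$ with $0<t\le\half$. The largest exponent of $u_{a,b}(t)$ is that of $u_{a,1}(c)$. So all its exponents lie in $[-\nu,\nu]$, and $(a,b)\in\Sigma$. In (S2) the first entry is $[u_{a,1}(c)]$, and its cofactor $[u_{a,b-1}(t-\half)]$ is a unit of $L$. The other entries lie in $L$ by induction. This proves the claim.

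Now $\pi$ is a factor of some $P\rtimes\one$, where $P=\langle y_1\rangle\times\dots\times\langle y_n\rangle$ and $|y_i|\le\nu$. By the claim, $[U\times P\rtimes\one]$ is an integral combination of classes of modules \eqref{monomial} for a suitable $U$.
\end{proof}

\subsection{Hecke algebras and $p$-adic groups}\label{groups}
This subsection is not used in the proofs. Barbasch and Moy \cite{BM2} reduced the unitarity problem for an affine Hecke algebra to the one for graded Hecke algebras with real central character. Barbasch and Ciubotaru \cite{BC} extended this to unequal labels. They also proved that the passage from a $p$-adic group to its Hecke algebra preserves unitarity for many Bernstein components. These include the Iwahori-spherical representations of any reductive group and the unipotent representations of simple adjoint groups.

For a classical group, the graded algebras which occur are products of algebras of types $A$, $B$, $C$, $D$, possibly extended by a finite group. Type $C$ is type $B$ with rescaled labels, and for $m=0$ the algebra $\HH_n$ is the algebra of type $D_n$ extended by a group of order two. By averaging, a module of such an extension is unitary exactly when its restriction is. Hence Theorem \ref{main} and \cite{Ta1} decide unitarity in these Bernstein components for all classical groups. We do not discuss the transfer to other components.

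\section{The intertwining operators}

\subsection{Definition}
For a simple root $\alpha$ put $\varphi_\alpha=s_\alpha-m_\alpha/\alpha$. These elements satisfy the braid relations and $\varphi_\alpha^2=1-m_\alpha^2/\alpha^2$. Right multiplication by the appropriate product $\varphi_w$ defines the standard intertwining operators
\[ J(A,B):A\times B\to B\times A,\qquad J(A,\pi):A\rtimes\pi\to A^\vee\rtimes\pi.\]
When $A$ is replaced by $A(z)$, they are rational functions of $z$ with values in the maps between two fixed representations of the Weyl group. They and their inverses have only real poles. They are functorial in $A$, $B$ and $\pi$. Writing $f\otimes g$ for the map induced by $f$ and $g$, we have
\begin{equation}\label{mult}
\begin{aligned}
J(A,B\rtimes\pi)&=(J(B,A^\vee)\otimes1)(1\otimes J(A,\pi))(J(A,B)\otimes1),\\
J(A\times B,\pi)&=(1\otimes J(A,\pi))(J(A,B^\vee)\otimes1)(1\otimes J(B,\pi)),
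\end{aligned}
\end{equation}
and the analogous formulas in type $A$. The products $J(B,A)J(A,B)$ and $J(A^\vee,\pi)J(A,\pi)$ are scalars if $A$, $B$, $\pi$ are irreducible. The operator $J(A,B)$ is regular and invertible if no exponent of $A$ is congruent modulo $\Z$ to an exponent of $B$. With respect to (H1), the adjoints of $J(A,B)$ and $J(A,\pi)$ are $J(B^h,A^h)$ and $J(A^{\vee h},\pi^h)$.

From now on $\pi$ is irreducible, and we write $u=u_k$ when $k$ is fixed. Let $B$ be an irreducible module of type $A$. We multiply $J(u(z),\pi)$ and $J(u(z),B)$ by real rational functions so that they become polynomial in $z$ and vanish nowhere. The results are denoted $K_\pi(z)$ and $R_B(z)$. They are unique up to real constants. For real $z$ the operator $K_\pi(z)$ is self-adjoint, and it defines an invariant Hermitian form on $u(z)\rtimes\pi$. We define a real even polynomial $D_\pi=D_{k,\pi}$ by
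\[ K_\pi(-z)K_\pi(z)=D_\pi(z).\]
The operator $R_B(z)$ is invertible if $u(z)\times B$ is irreducible, and also if $B$ is a product of modules with this property. By \eqref{mult},
\begin{equation}\label{conj}
J(u(z),B\rtimes\pi)=g_B(z)\,(R_B(-z)^{-1}\otimes1)(1\otimes J(u(z),\pi))(R_B(z)\otimes1),
\end{equation}
where the real rational function $g_B$ depends only on $k$ and $B$.

We put $R=R_u$. Since $u\times u$ is irreducible, we may assume that $R(0)=1$. Then $R(z)$ is positive definite for $-1<z<1$. The operator $J(u(z),u(s)\rtimes\pi)$ is a scalar multiple of
\begin{equation}\label{outer}
\K(z)=(R(z+s)\otimes1)(1\otimes K_\pi(z))(R(z-s)\otimes1).
\end{equation}

\begin{lemma}\label{R}
The derivative $R'(0)$ is not a scalar, and neither is $R(z)$ for $z\ne0$. The polynomial $R(-z)R(z)$ has a zero of odd order at $z=1$.
\end{lemma}

\begin{proof}
Let $d=ab$. On the generating subspaces of $u(z)\times u$ and $u\times u(z)$, the element $x_1+\dots+x_d$ acts by $dz$ and by $0$. So the identity map is not an intertwiner for $z\ne0$, nor is it one modulo $z^2$.

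By (S3), the Jantzen filtration of $R(z)$ at $z=1$ has at most two nonzero layers. Their degrees are $0$ and the order of $R(-z)R(z)$. By (S4), the form $R(z)$ on $u(z/2)\times u(-z/2)$ ceases to be definite at $z=1$. So this order is odd.
\end{proof}

\subsection{Passage to tensor products}\label{SW}
Let $V=V_+\oplus V_-$ be a vector space. In each argument, we take $\dim V_\pm$ large compared with the ranks and exponents of the finitely many modules involved. The group $W_n$ acts on $V^{\otimes n}$, the $i$-th sign change acting by $\pm1$ on $V_\pm$ in the $i$-th place. Put
\[ V_\pi=V^{\otimes n}\otimes_{W_n}\pi,\qquad V_A=V^{\otimes d}\otimes_{S_d}A.\]
These functors are exact and faithful on representations of the Weyl groups. We have $V_{A\times B}=V_A\otimes V_B$ and $V_{A\rtimes\pi}=V_A\otimes V_\pi$, and $f\otimes g$ becomes the usual tensor product. The space $V_u$ is an irreducible representation of $GL(V)$, and all operators of type $A$ commute with $GL(V)$.

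The \emph{coefficients} of a linear map $f:E\otimes F\to E'\otimes F'$ are the maps $(\lambda\otimes1)(f):F\to F'$, where $\lambda$ is a linear form on $\Hom(E,E')$. They form the image of the partial transpose $f^t:E'^*\otimes E\to F'\otimes F^*$. If $f\otimes1$ maps $E\otimes Z$ into $E'\otimes Z'$, where $Z\subset F\otimes V_\pi$ and $Z'\subset F'\otimes V_\pi$, then every coefficient of $f$ maps $Z$ into $Z'$.

\begin{lemma}\label{supp}
If $X$ is a nonzero submodule of $A\rtimes\pi$, then the space $(\End(V_A)\otimes1)V_X$ is all of $V_A\otimes V_\pi$.
\end{lemma}

\begin{proof}
This space is $V_A\otimes E$, with $E$ stable under $GL(V_+)\times GL(V_-)$. By Schur--Weyl duality, $E=V_{\pi_0}$ for a $W_n$-stable subspace $\pi_0\subset\pi$. By (H1), the annihilator of $X$ is a proper submodule of $A^h\rtimes\pi^h$ which contains $1\otimes A^h\otimes\pi_0^\perp$. Since $\pi^h$ is irreducible, $\pi_0^\perp=0$.
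\end{proof}

Let $\mathfrak b\subset\End(V_u)$ be the space of coefficients $(\lambda\otimes1)(R'(0))$ with $\lambda(1)=0$.

\begin{lemma}\label{alg}
\begin{itemize}
\item[(i)] A unital subalgebra of $\End(V_u)$ which is normalized by $GL(V)$ is either $\C$ or $\End(V_u)$.
\item[(ii)] If $X$ is a nonzero submodule of $u(z)\rtimes\pi$ and $V_X$ is stable under $\mathfrak b\otimes1$, then $X=u(z)\rtimes\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The radical of the subalgebra maps $V_u$ onto a proper subrepresentation, so it is zero. The central idempotents are fixed by the connected group $GL(V)$, so they are scalars. The subalgebra is therefore $\End(E)\otimes1$ for a factorization $V_u=E\otimes E'$ of $\mathfrak{sl}(V)$-modules. A tensor product of two nontrivial modules of a simple Lie algebra is reducible, so $E$ or $E'$ has dimension one.

(ii) If $\mathfrak b$ consisted of scalars, $R'(0)$ would lie in $\End(V_u)\otimes1+1\otimes\End(V_u)$. Being invariant, it would be a scalar, contrary to Lemma \ref{R}. So $\mathfrak b$ generates $\End(V_u)$ by (i), and Lemma \ref{supp} applies.
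\end{proof}

\begin{lemma}\label{cross}
The inverse of $J(u(z),B)^t$ is regular for $|z|\le1$. In particular, for $0<|z|<1$ every element of $\End(V_u)$ is a coefficient of $R(z)$.
\end{lemma}

\begin{proof}
Let $N=\dim V$. On $V\otimes V$ we have $J(\langle x\rangle,\langle y\rangle)=P+(x-y)^{-1}$, where $P$ is the flip. Up to a flip, its partial transpose is $1+Q/(x-y)$, where $Q$ has rank one and $Q^2=NQ$. The inverse is $1-Q/(x-y+N)$, which is regular in the required range when $N$ is large.

Now write $u$ and $B$ as quotients of products of modules $\langle y\rangle$. For such products, $J^t$ is a composition of operators of the above kind. By functoriality, $J(u(z),B)^t$ and its inverse are induced on a fixed subquotient. For $0<|z|<1$ the operator $J(u(z),u)$ is itself regular, so its partial transpose is bijective.
\end{proof}

The next lemma recovers $K_\pi$ from $K_X$ when $X$ is an irreducible submodule of $B\rtimes\pi$. Let $\iota:V_X\to V_B\otimes V_\pi$ be the inclusion, and put
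\[ \Psi(z)=(J(u(z),B)\otimes1)(1\otimes\iota):V_u\otimes V_X\to V_B\otimes V_u\otimes V_\pi.\]
Contraction in the first place turns $\Psi(z)$ into a map
\[ \Phi(z):V_B^*\otimes V_u\otimes V_X\to V_u\otimes V_\pi.\]

\begin{lemma}\label{recover}
The map $\Phi(z)$ has a right inverse $\Theta(z)$ which is regular for $|z|\le1$. A suitable multiple $G(z)$ of $K_\pi(z)$ by a rational function satisfies
\begin{equation}\label{G}
G(z)\Phi(z)=\Phi(-z)(1\otimes K_X(z)).
\end{equation}
\end{lemma}

\begin{proof}
The contraction $\iota':V_B^*\otimes V_X\to V_\pi$ of $\iota$ is surjective by Lemma \ref{supp}, and $\Phi(z)=(1\otimes\iota')(J(u(z),B)^t\otimes1)$. So Lemma \ref{cross} provides $\Theta$. Equation \eqref{G} is the restriction of \eqref{conj} to $V_u\otimes V_X$, multiplied by $R_B(-z)$ and contracted.
\end{proof}

\section{Reducibility points}

\subsection{The three conditions}

\begin{defn}
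Let $\Red(\pi)$ be the set of points $(k,s)$ for which $u_k(s)\rtimes\pi$ is reducible. For any point $p=(k,s)$, let $n_p(\pi)$ be the number of zeroes of $D_{k,\pi}$ in the open interval $(s,1-s)$, counted with multiplicity. With respect to $\pi$, we call $p$
\begin{itemize}
\item \emph{removable} if $p\notin\Red(X)$ for every factor $X$ of $u_k(s)\rtimes\pi$;
\item \emph{isolated} if $(l,t)\notin\Red(\pi)$ whenever $l$ is a neighbour of $k$ and $t<\half-s$;
\item \emph{even} if $n_p(\pi)$ is even.
\end{itemize}
\end{defn}

The following proposition plays the part of the completeness theorem for the $R$-group. It shows in particular that $\Red(\pi)$ has finitely many points over each $k$.

\begin{prop}\label{crit}
\begin{itemize}
\item[(i)] For $0<|s|<\half$, every proper submodule of $u(s)\rtimes\pi$ lies in $\ker K_\pi(s)$. So $u(s)\rtimes\pi$ is irreducible if and only if $K_\pi(s)$ is invertible.
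\item[(ii)] $u\rtimes\pi$ is irreducible if and only if $K_\pi(0)$ is a scalar.
\end{itemize}
\end{prop}

\begin{proof}
Let $X$ be a submodule of $u(s)\rtimes\pi$. By functoriality, the operator \eqref{outer} preserves $V_u\otimes V_X$ for all $z$.

(i) Take $z=s$. Since $R(0)=1$, the coefficients of $R(2s)$ map $K_\pi(s)V_X$ into $V_X$. If $K_\pi(s)X\ne0$, then $X$ is the whole module by Lemmas \ref{cross} and \ref{supp}.

(ii) Suppose that $K_\pi(0)=1$. Then $\K'(0)=2R'(0)\otimes1+1\otimes K_\pi'(0)$, so $V_X$ is stable under $\mathfrak b\otimes1$, and Lemma \ref{alg} applies. The converse is Schur's lemma.
\end{proof}

\subsection{Behaviour under induction}

\begin{lemma}\label{inherit}
Let $X$ be a factor of $B\rtimes\pi$, and suppose that $R_B(s)$ and $R_B(-s)$ are invertible. Then $\ord_sD_X\le\ord_sD_\pi$. If $(k,s)\in\Red(X)$ then $(k,s)\in\Red(\pi)$, and the converse holds if $X=B\rtimes\pi$.

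In particular, $\Red(X)\subset\Red(\pi)$ if $B=u_l(t)$ with $|t|\le\half$. In this case, a point which is removable for $\pi$ is removable for $X$.
\end{lemma}

\begin{proof}
The operator $(R_B(-z)^{-1}\otimes1)(1\otimes K_\pi(z))(R_B(z)\otimes1)$ is regular at $z=\pm s$. It is invertible at $s$, or a scalar at $s=0$, exactly when $K_\pi$ is. By \eqref{conj} it induces a multiple of $K_X(z)$ on $u(z)\rtimes X$. With Proposition \ref{crit} and (S1), this gives all statements but the last. For the last one, note that a factor of $u(s)\rtimes X$ is a factor of $B\rtimes Y$ for some factor $Y$ of $u(s)\rtimes\pi$.
\end{proof}

Thus, if $p$ is removable for $\pi$, every factor $Y$ of $U_p\rtimes\pi$ satisfies
\begin{equation}\label{fewer}
\Red(Y)\subset\Red(\pi)\setminus\{p\}.
\end{equation}

\begin{cor}\label{deform}
Let $A=u_{k_1}(t_1)\times\dots\times u_{k_r}(t_r)$.
\begin{itemize}
\item[(i)] Suppose that $|t_i|<\half$ and $(k_i,t)\notin\Red(\pi)$ for all $i$ and all $t\le|t_i|$. Then $A\rtimes\pi$ is irreducible, and it is unitary if and only if $\pi$ is.
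\item[(ii)] Suppose that $|t_i|\le\half$ and $(k_i,t)\notin\Red(\pi)$ for all $i$ and all $t<|t_i|$. If $\pi$ is unitary, then so are all factors of $A\rtimes\pi$.
\end{itemize}
\end{cor}

\begin{proof}
(i) Replace each $t_i$ by $\lambda t_i$, with $0\le\lambda\le1$. By Lemma \ref{inherit} and induction on $r$, all these modules are irreducible. Now use (H1)--(H3).

(ii) By (H1) we may omit the terms with $t_i=0$. Then apply (i) for $\lambda<1$ and pass to the limit.
\end{proof}

\subsection{Reducibility points of unitary modules}
For a unitary module, the reducibility points can be removed one at a time.

\begin{prop}\label{persist}
Let $\pi$ be unitary, let $p=(k,s)\in\Red(\pi)$, and let $q\ne p$ be a point.
\begin{itemize}
\item[(i)] The point $p$ is removable.
\item[(ii)] Some irreducible summand $Y$ of $U_q\rtimes\pi$ has $p\in\Red(Y)$.
\item[(iii)] If no exponent of $U_q$ is congruent modulo $\Z$ to an exponent of $u_k(s)$, then all irreducible summands have this property.
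\end{itemize}
\end{prop}

\begin{proof}
(i) Let $X$ be a factor of $u(s)\rtimes\pi$. If $s>0$, then $u(-s)\rtimes X$ is a subquotient of the unitary module $U_p\rtimes\pi$, so it is semisimple. By Proposition \ref{crit}(i) it is irreducible.

If $s=0$, then $K_\pi(0)$ is nonzero and self-adjoint for a definite form, and its square is a scalar. So it is invertible and semisimple, and we may assume that $X$ lies in an eigenspace. Then $\K(0)=1\otimes K_\pi(0)$ is a nonzero scalar on $u\rtimes X$. So $K_X(0)$ is a scalar.

(ii) Let $B=U_q$. We first claim that if $\xi\in\End(V_u)$ is not a scalar, then $R_B(s)(\xi\otimes1)R_B(s)^{-1}$ has a coefficient which is not a scalar. This property passes from two modules to their product, so it suffices to prove it for $B=u_l(t)$ with $(l,t)\ne(k,s)$ and $|t|<\half$.

The $\xi$ for which all coefficients are scalars form a subalgebra normalized by $GL(V)$. Suppose that it is not $\C$. By Lemma \ref{alg}(i), applied first to $V_u$ and then to $V_B$, the operator $R_B(s)$ conjugates $\End(V_u)\otimes1$ onto $\End(V_B)\otimes1$. It is then a tensor product of two isomorphisms of $SL(V)$-modules. So $l=k$ and $R(s-t)$ is a scalar, contrary to Lemma \ref{R}. This proves the claim.

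Suppose now that $u(s)\rtimes Y$ is irreducible for all irreducible summands $Y$. Let $X$ be the kernel of $K_\pi(s)$ if $s>0$, and an eigenspace of $K_\pi(0)$ if $s=0$. It is a proper nonzero submodule. The operator in the proof of Lemma \ref{inherit}, at $z=s$, is zero or invertible on each $u(s)\rtimes Y$, and it is a scalar there if $s=0$. Hence
\[ V_B\otimes V_X=(R_B(s)\otimes1)(V_u\otimes V_{Y'})\]
for a submodule $Y'$ of $B\rtimes\pi$. So $V_X$ is stable under the coefficients of all $R_B(s)(\xi\otimes1)R_B(s)^{-1}$. These generate $\End(V_u)$, by the claim and Lemma \ref{alg}(i). This contradicts Lemma \ref{supp}.

(iii) Apply Lemma \ref{recover} to $Y\subset U_q\rtimes\pi$. Here $\Phi$ is regular, hence surjective, at $\pm s$. Suppose that $p\notin\Red(Y)$. Then \eqref{G} shows that $G$ is regular and invertible at $s$, and that $G(0)$ is a scalar if $s=0$. This contradicts $p\in\Red(\pi)$.
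\end{proof}

\section{Determination of the unitary dual}

The proof goes by induction on the number of reducibility points. We first show that a suitably chosen point $p=(k,s)$ splits $\pi$ into two modules with fewer reducibility points. If both are unitary, then exactly one of $\pi$ and $u_k(x)\rtimes\pi$ is unitary, for $x$ slightly larger than $s$. We then show that the parity of $n_p(\pi)$ tells which one.

\subsection{Decomposition at an extreme point}
For $k=(a,b)$ put $k^-=(a-1,b-1)$. We call $(k,s)\in\Red(\pi)$ \emph{extreme} if $\Red(\pi)$ contains neither $(k^-,s)$ nor any $(k,t)$ with $t<s$.

\begin{prop}\label{two}
Let $(k,s)\in\Red(\pi)$ be extreme and removable. Then $u(s)\rtimes\pi$ has exactly two factors $X_+,X_-$. If $s=0$, they are eigenspaces of $K_\pi(0)$ with opposite nonzero eigenvalues. If $s>0$, they are the kernel and the image of $K_\pi(s)$, and $\ord_sD_\pi=1$.
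\end{prop}

\begin{proof}
(1) Put $c=u_{k^-}$. The tableaux whose first $a+b-1$ entries fill the first row and column span a submodule $H_1\otimes c$ of the restriction of $u$. So $u$ is a quotient of $H_1\times c$. By (H1) we get an embedding $j:u\to H\times c$, where $H=H_1^h$. The module $H$ is a quotient of a product of modules $\langle y\rangle$ with distinct $y$.

We claim that $J(u(z),H)$ has only simple poles. Let $d=ab$. The element $x_d$ acts on $u$ by a scalar $\beta$. The operator $J(u(z),\langle y\rangle)$ sends $1\otimes v$ to an eigenvector $\varphi_w\otimes v$ of $x_{d+1}$ with eigenvalue $y$. The difference $\varphi_w\otimes v-w\otimes v$ lies in the span of the $S_d$-translates of the generating subspace, on which $x_{d+1}$ acts by $z+\beta$. Hence
\[ (y-z-\beta)\,\varphi_w\otimes v=(x_{d+1}-z-\beta)\,w\otimes v.\]
So $J(u(z),\langle y\rangle)$ has at most a simple pole at $z=y-\beta$, and no other pole. The claim follows by multiplicativity.

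(2) The module $\pi'=c(s)\rtimes\pi$ is irreducible, since $(k,s)$ is extreme. Write $R_c$ for $R_{c(s)}$, which is invertible at $\pm s$. Up to a function which is regular and nonzero at $s$,
\begin{equation}\label{prime}
K_{\pi'}(z)=(R_c(-z)^{-1}\otimes1)(1\otimes K_\pi(z))(R_c(z)\otimes1).
\end{equation}
Let $X$ be an irreducible submodule of $u(s)\rtimes\pi$, and consider the proper subspace
\[ I=(R_c(s)^{-1}\otimes1)(V_c\otimes V_X)\subset V_u\otimes V_{\pi'}.\]
We apply Lemma \ref{recover} to the embedding $X\subset H(s)\rtimes\pi'$ given by $j$. Thus $G$ is a multiple of $K_{\pi'}$. By multiplicativity and functoriality there is a scalar function $f$ such that, on $V_u\otimes V_X$,
\[ \Psi(z)=f(z)\,(1\otimes R_c(z)^{-1}\otimes1)(j\otimes1\otimes1)(R(z-s)\otimes1).\]
At $z=s$, the operator which follows $f(z)$ is injective with image in $V_H\otimes I$. By (1) we conclude that $\Phi$ has at most a simple pole at $s$, and that its residue has image in $I$.

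(3) Let $s>0$. The right hand side of \eqref{G} is regular and surjective at $s$. Indeed, $J(u(-s),H(s))$ is regular, and $K_X(s)$ is invertible because $(k,s)$ is removable. It follows that $G$ is regular at $s$. It also follows that $G^{-1}$ has at most a simple pole, with a residue whose image lies in $I$.

From $v=G(z)^{-1}G(z)v$ we see that $\ker G(s)$ lies in the image of this residue. Hence $G(s)\neq0$, and \eqref{prime} shows that $\ker K_\pi(s)\subset X$. So $\ker K_\pi(s)=X$. Since $K_\pi(z)^{-1}=K_\pi(-z)/D_\pi(z)$, we also get $\ord_sD_\pi=1$, and therefore $\im K_\pi(s)=\ker K_\pi(-s)$. This module is irreducible, by the same argument with $-s$ in place of $s$.

(4) Let $s=0$, and normalize $K_X(0)=1$. Then
\[ G(z)=\Phi(-z)(1\otimes K_X(z))\Theta(z).\]
Both $\Phi(z)+\Phi(-z)$ and $\Phi(-z)(1\otimes K_X(z)-1)$ are regular at $0$, so $G$ is regular at $0$. The composition of $\Phi$ with the projection modulo $I$ is regular too. So $G(0)-1$ has image in $I$.

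By \eqref{prime}, $K_\pi(0)$ acts on $(u\rtimes\pi)/X$ by a nonzero scalar $\lambda$. Then $K_\pi(0)^2=\lambda^2$, and $K_\pi(0)$ is not a scalar. So $X$ is the eigenspace for $-\lambda$. The same argument applies to an irreducible submodule of the other eigenspace.
\end{proof}

\subsubsection{Signs}
In what follows, statements about signs at $y$ are meant for $y$ outside a finite set. Let $0<y<\half$, and suppose that $(k,t)\notin\Red(\pi)$ for all $t\le y$. Then we can write $J(u_k(z),\pi)=r(z)N(z)$, where $r$ is a real rational function, $N$ is regular and invertible on $[0,y]$, and $N(0)=1$. The sign
\[ \e_k(\pi,y)=\sgn r(y)\]
does not depend on the factorization. If $\pi$ is unitary, then $N(y)$ is positive definite. If $X$ is a factor of $B\rtimes\pi$ and $R_B$ is invertible on $[-y,y]$, then \eqref{conj} gives
\begin{equation}\label{signs}
\e_k(X,y)=\e_k(\pi,y)\,\sgn g_B(y).
\end{equation}

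\begin{prop}\label{dich}
Let $p=(k,s)\in\Red(\pi)$ be extreme and removable. Let $s<x<\half$, and suppose that $(k,t)\notin\Red(\pi)$ for $s<t\le x$. Then $U_p\rtimes\pi$ is an orthogonal sum of two irreducible modules $Y_\pm$, and
\[ \e_k(Y_+,x)=-\e_k(Y_-,x).\]
If $Y_+$ and $Y_-$ are unitary, then exactly one of $\pi$ and $u(x)\rtimes\pi$ is unitary.
\end{prop}

\begin{proof}
Let $X_\pm$ be as in Proposition \ref{two}, and normalize $K_{X_\pm}(0)=1$. The operator $\K(z)$ of \eqref{outer} induces $f_\pm(z)K_{X_\pm}(z)$ on $u(z)\rtimes X_\pm$, for polynomials $f_\pm$. These have no zeroes in $[0,x]$ except possibly $s$. If $s=0$, then $f_+(0)=-f_-(0)\ne0$.

Let $s>0$. Then $\K(0)$ is a scalar, so $f_+(0)=f_-(0)$. The operator $\K(s)=(R(2s)\otimes1)(1\otimes K_\pi(s))$ vanishes on $u(s)\rtimes X_+$. Since $\K(-z)\K(z)$ has a simple zero at $s$, we get $\ord_sf_+=1$. If $f_-(s)$ were zero, the coefficients of $R(2s)$ would map $\im K_\pi(s)$ into $V_{X_+}$. This contradicts Lemmas \ref{cross} and \ref{supp}.

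In both cases $\e_k(X_+,x)=-\e_k(X_-,x)$. The factors of $U_p\rtimes\pi$ are $Y_\pm=X_\pm$ if $s=0$, and $Y_\pm=u(-s)\rtimes X_\pm$ if $s>0$. Their signs are opposite by \eqref{signs}, so they are not isomorphic. A Hermitian module with two inequivalent Hermitian factors is their orthogonal sum.

Suppose that $Y_\pm$ are unitary. The form induced from $\pi$ is then definite on $Y_\pm$, say of sign $\eta_\pm$. By (H1), $\pi$ is unitary exactly when $\eta_+=\eta_-$. Next, $J(U_p,u(-x))$ is the adjoint of $J(u(x),U_p)$. So by \eqref{mult}, the induced form on $U_p\rtimes(u(x)\rtimes\pi)$ is equivalent, up to a scalar, to the form defined by $J(u(x),U_p\rtimes\pi)$. The latter is definite of sign $\eta_\pm\e_k(Y_\pm,x)$ on $u(x)\rtimes Y_\pm$. So $u(x)\rtimes\pi$ is unitary exactly when $\eta_+=-\eta_-$.
\end{proof}

\subsection{Counting zeroes}\label{count}
In this subsection $p=(k,s)$ is any point which is isolated for $\pi$, and $0<y<\half-s$. We relate the zeroes of $D_\pi$ to the signs at the neighbours of $k$.

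Let $T=u(\half)\times u(-\half)$. Let $T_+$ be an irreducible submodule and let $T_-=T/T_+$. By (S3), these are the products of the Speh modules at opposite neighbours of $k$. The modules $T_\pm\rtimes\pi$ are irreducible by Corollary \ref{deform}. They are not isomorphic, because the spaces $V_{T_\pm}\otimes V_\pi$ have different characters. We have $T^\vee=T$, and by \eqref{mult} the operator $J(T(y),\pi)$ is a scalar multiple of
\[ F(y)=(1\otimes K_\pi(y+\half))(R(2y)\otimes1)(1\otimes K_\pi(y-\half)).\]
The scalar $E(y)=F(-y)F(y)$ is a positive multiple of $D_\pi(\half+y)D_\pi(\half-y)$. Hence
\begin{equation}\label{Esign}
\sgn E(y)=(-1)^{n_p(\pi)}\qquad\text{for $y$ close to }\half-s.
\end{equation}

By functoriality $F(y)$ is block triangular. Up to a common scalar function, its diagonal blocks are the operators $J(T_\pm(y),\pi)$, followed by fixed isomorphisms $T_\pm^\vee\cong T_\pm$. We expand these operators by \eqref{mult}. Since $p$ is isolated, the blocks have the form $r_\pm(y)N_\pm(y)$, where $N_\pm$ is regular and invertible on $[0,\half-s)$ and $N_\pm(0)=1$. Here $r_\pm$ is a constant times a real rational function. The $N_\pm(y)$ are self-adjoint for the forms induced from $\pi$ and the unitary modules $T_\pm$.

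\begin{lemma}\label{fusion}
The ratio $r_+(y)/r_-(y)$ is real and has the sign of $E(y)$. Consequently
\begin{equation}\label{four}
\sgn E(y)=\gamma_k(y)\prod_l\e_l(\pi,y),
\end{equation}
where $l$ runs over the neighbours of $k$, and $\gamma_k(y)$ depends neither on $\pi$ nor on $m$.
\end{lemma}

\begin{proof}
The expansion just described shows that the first statement implies the second. To prove the first, we compare the orders at each $y_0>0$ and the signs near $0$.

Let $0<y_0<\half-s$. If $F(y_0)=0$, then $K_\pi(y_0+\half)$ annihilates $(\End(V_u)\otimes1)\im K_\pi(y_0-\half)$, by Lemma \ref{cross}. This contradicts Lemma \ref{supp}. So $F(y_0)\neq0$, and likewise $F(-y_0)\ne0$.

Let $\lambda_\pm$ be the orders of $r_\pm$ at $y_0$, and let $\mu$ be the order of the off-diagonal block. Then $\min(\lambda_+,\lambda_-,\mu)=0$. The blocks of $F^{-1}$ have orders $-\lambda_+$, $-\lambda_-$ and $\mu-\lambda_+-\lambda_-$. So $F^{-1}$ has order $-\lambda_+-\lambda_-$. Since $F(y)^{-1}=F(-y)/E(y)$, we get $\ord_{y_0}E=\lambda_++\lambda_-$. Thus $E$ and $r_+/r_-$ change sign at the same points.

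Let $e=\ord_{1/2}D_\pi$. For small $y>0$ the sign of $E(y)$ is $(-1)^e$. If $e=0$, then $F(0)$ is a nonzero scalar, so $r_+(0)=r_-(0)$ and we are done.

Let $e>0$, so that $F(0)=0$. The module $u(\half)\rtimes\pi$ has length at most two, because $T\rtimes\pi$ has length two. Hence $\im K_\pi(-\half)=\ker K_\pi(\half)$. Call this submodule $X$. The derivative $F'(0)$ is an endomorphism of $T\rtimes\pi$. Modulo $1\otimes\End(V_u\otimes V_\pi)$ it equals
\[ 2\,(1\otimes K_\pi(\half))(R'(0)\otimes1)(1\otimes K_\pi(-\half)).\]
If $F'(0)$ were a scalar, $V_X$ would be stable under $\mathfrak b\otimes1$, contrary to Lemma \ref{alg}. Since the two factors of $T\rtimes\pi$ are not isomorphic, the eigenvalues $r'_\pm(0)$ of $F'(0)$ are therefore distinct. But $F'(0)^2=-\half E''(0)$ is a scalar. So $r_+'(0)=-r_-'(0)\ne0$ and $e=1$, as required.
\end{proof}

\begin{lemma}\label{parity}
Let $X$ be a factor of $u_j(t)\rtimes\pi$, where either $|t|<\half$, or $j=k$ and $|t|<1$. Then $p$ is isolated for $X$. The difference $n_p(X)-n_p(\pi)$ is odd if and only if $j=k$ and $s<|t|<1-s$.
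\end{lemma}

\begin{proof}
By (S1), $u_l(z)\times u_j(t)$ is irreducible for every neighbour $l$ of $k$ and all $|z|<\half$. So $p$ is isolated for $X$ by Lemma \ref{inherit}. By \eqref{signs}, \eqref{Esign} and \eqref{four}, the parity of $n_p(X)-n_p(\pi)$ depends only on $p$, $j$ and $t$. We may therefore take $\pi=\one$ and $m$ large.

Then $X=u_j(t)\rtimes\one$, and $K_\one(z)$ is invertible for $|z|\le1$, by Lemma \ref{base}. Put $B=u_j(t)$. For $0<z<1$, the operators $R_B(\pm z)$ in \eqref{conj} are invertible unless $j=k$ and $z=1-|t|$. In that case exactly one of them is singular, and $D_X$ has a zero of odd order by Lemma \ref{R}.
\end{proof}

\begin{lemma}\label{far}
Suppose that $\pi$ is unitary and has no reducibility point over $k$, and that $n_p(\pi)$ is even. Then all factors of $u(1-s)\rtimes\pi$ are unitary.
\end{lemma}

\begin{proof}
Take $y$ close to $\half-s$ and put $x=y+\half$. By (H3) it suffices to show that $K_\pi(x)$ is definite. For $y-\half\le z\le0$, consider the invertible operator
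\[ F_z=(1\otimes K_\pi(x))(R(x+z)\otimes1)(1\otimes K_\pi(z)).\]
At the left end point it is $F(y)$. The $N_\pm(y)$ are positive definite, and $r_+(y)/r_-(y)>0$ by Lemma \ref{fusion}. So the eigenvalues of $F(y)$ lie on one open ray.

By the braid relations, $(R(x-z)\otimes1)F_z$ is self-adjoint. For $z>y-\half$ the operator $R(x-z)$ is positive definite, so the eigenvalues of $F_z$ are real. By continuity they all have the same sign, which means that $(R(x-z)\otimes1)F_z$ is definite. At $z=0$ this operator is a scalar multiple of $(R(x)\otimes1)(1\otimes K_\pi(x))(R(x)\otimes1)$.
\end{proof}

\subsection{The unitary modules}

\begin{prop}\label{nec}
If $\pi$ is unitary, then every $p=(k,s)\in\Red(\pi)$ is isolated and even.
\end{prop}

\begin{proof}
(1) We first assume that $p$ is isolated and show that it is even. Suppose that $n_p(\pi)$ is odd. Let $\Omega$ be the set of pairs $(a',b')$ with $|a-a'|\le1$ and $|b-b'|\le1$. If $q\ne p$ is a reducibility point over $\Omega$, we replace $\pi$ by a summand of $U_q\rtimes\pi$ as in Proposition \ref{persist}(ii). This removes $q$ by \eqref{fewer}, and it keeps $n_p$ odd by Lemma \ref{parity}. So we may assume that $p$ is the only reducibility point over $\Omega$. In particular $p$ is extreme.

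Fix $s<x<\half$ and put $\pi'=u(x)\rtimes\pi$. This module is irreducible, and by Proposition \ref{dich} it is not unitary. We will reach a contradiction by showing that it is.

The factors $X_\pm$ of $u(s)\rtimes\pi$ have no reducibility points over $\Omega$. They are unitary by Corollary \ref{deform}(i), because the $Y_\pm$ are. So the factors of $u(s)\rtimes\pi'$ are the irreducible unitary modules $X'_\pm=u(x)\rtimes X_\pm$. They have no reducibility points over $\Omega$, and $n_p(X'_\pm)$ is even by Lemma \ref{parity}. By Lemma \ref{far}, all factors of $u(1-s)\times u(-s)\rtimes\pi'$ are unitary. Put $A=u_{a+1,b}\times u_{a-1,b}$. By (S3), all factors of $A(\half-s)\rtimes\pi'$ are unitary.

If $s>0$, Corollary \ref{deform}(i) now shows that $\pi'$ is unitary. Let $s=0$. The factors of $A(\half)\rtimes\pi'$ have no reducibility points over the neighbours of $k$. By Corollary \ref{deform}(ii), all factors of $A(-\half)\times A(\half)\rtimes\pi'$ are unitary. By (S3), they include the factors of
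\[ u_{a+1,b+1}\times u_{a+1,b-1}\times u_{a-1,b+1}\times u_{a-1,b-1}\rtimes\pi'.\]
Again Corollary \ref{deform}(i) shows that $\pi'$ is unitary.

(2) Let $Q$ be the set of $(l,t)\in\Red(\pi)$ with $l$ a neighbour of $k$ and $t<\half-s$. Suppose that $Q$ contains a point $q=(l,t)$. Using Proposition \ref{persist}(ii), we remove the other points of $Q$ and the point $(l^-,t)$, while keeping $q$. The exponents of $u_k$ differ by elements of $\half+\Z$ from those at the neighbours of $k$ and at $l^-$. So Proposition \ref{persist}(iii) applies, and $p$ is kept as well. We may thus assume that $Q=\{q\}$ and that $q$ is extreme.

Now $U_q\rtimes\pi=Y_+\oplus Y_-$ by Proposition \ref{dich}. For both summands, $p$ is an isolated reducibility point, again by Proposition \ref{persist}(iii). Let $y$ be close to $\half-s$. The signs $\e_l(Y_\pm,y)$ are opposite, while the signs at the other neighbours of $k$ agree by \eqref{signs}. By \eqref{Esign} and \eqref{four}, one of the numbers $n_p(Y_\pm)$ is odd. This contradicts (1).
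\end{proof}

\begin{thm}\label{main}
Let $m\in\R$, and let $\pi$ be an irreducible $\HH_n$-module with real central character, whose exponents lie in $[-\nu,\nu]$. The following are equivalent.
\begin{itemize}
\item[(i)] $\pi$ is unitary.
\item[(ii)] Every reducibility point of $\pi$ is removable, isolated and even.
\item[(iii)] Every reducibility point $((a,b),s)$ of $\pi$ with $a+b\le2\nu+2$ is removable, isolated and even.
\end{itemize}
\end{thm}

\begin{proof}
By Propositions \ref{persist}(i) and \ref{nec}, it remains to show that (iii) implies (i). Fix $\Sigma$ as in Lemma \ref{laurent}. Consider the class of irreducible modules, of any rank, which satisfy (iii) and the conclusion of that lemma for this $\Sigma$. It contains the given module. By Lemmas \ref{inherit} and \ref{parity}, it is closed under passing from $\pi$ to a factor of $U_q\rtimes\pi$, for $q$ over $\Sigma$. We show that every $\pi$ in this class is unitary, by induction on the number of its reducibility points over $\Sigma$.

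(1) Suppose that there are none. Take $U$ as in Lemma \ref{laurent}. By Corollary \ref{deform}(i), $Z=U\rtimes\pi$ is irreducible, and it suffices to show that $Z$ is unitary. It is a factor of a module \eqref{monomial}. We reorder this module as $A\times A_0\rtimes\one$, where $A_0$ collects the terms with exponents in $\pm m+\Z$.

If $u_k(t)$ occurs in $A_0$ and $0\le t'<|t|$, then $u_k(t')$ has no exponent in $\pm m+\Z$. So all factors of $A_0\rtimes\one$ are unitary, by Lemma \ref{base} and Corollary \ref{deform}(ii). Choose one of them, $Z_0$, such that $Z$ is a factor of $A\rtimes Z_0$.

Let $U'$ be the product of the $U_q$, for the reducibility points $q$ of $Z_0$ over $\Sigma$. The factors of $U'\rtimes Z_0$ are unitary, and by \eqref{fewer} they have no reducibility points over $\Sigma$. By Corollary \ref{deform}(ii), all factors of $A\times U'\rtimes Z_0$ are unitary. One of them is $U'\rtimes Z$. By Corollary \ref{deform}(i), $Z$ is unitary.

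(2) Otherwise, choose $p=(k,s)\in\Red(\pi)$ with $a+b$ minimal, and then with $s$ minimal. It is extreme and lies over $\Sigma$. By \eqref{fewer} and the induction hypothesis, the two summands of $U_p\rtimes\pi$ are unitary. By Proposition \ref{dich}, one of $\pi$ and $\pi'=u(x)\rtimes\pi$ is unitary, for $x$ slightly larger than $s$. Now $p\in\Red(\pi')$ by Lemma \ref{inherit}, and $n_p(\pi')$ is odd by Lemma \ref{parity}. So $\pi'$ is not unitary by Proposition \ref{nec}. Hence $\pi$ is unitary.
\end{proof}

\subsubsection{A remark on multiplicities}
The first two conditions refer only to composition series. The third can be put in the same form.

\begin{prop}\label{steps}
Let $p=(k,s)$ be isolated for $\pi_0=\pi$. As long as $u(x)\rtimes\pi_i$ is reducible for some $s<x<1-s$, choose such an $x$ and a factor $\pi_{i+1}$ of this module. The process stops, and the number of steps is congruent to $n_p(\pi)$ modulo $2$.
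\end{prop}

\begin{proof}
By Lemma \ref{parity}, $p$ stays isolated and each step changes the parity of $n_p$. By (S3) and Corollary \ref{deform}, the module $u(x-1)\times u(x)\rtimes\pi_i$ has length two. So $u(1-x)\rtimes\pi_{i+1}$ is irreducible, and $D_{\pi_{i+1}}(1-x)\ne0$. At the other points of $(s,1-s)$ the order of $D$ does not increase, by Lemma \ref{inherit} and (S1). Hence $n_p$ decreases strictly. When the process stops, $n_p=0$.
\end{proof}

The unitary dual is thus determined by the decomposition of the modules $u_k(x)\rtimes\pi$ in the Grothendieck group.

\subsubsection{Good parity and induced discrete series}

\begin{cor}\label{good}
If all exponents of $\pi$ lie in $\pm m+\Z$, then $\pi$ is unitary if and only if all its reducibility points are removable.
\end{cor}

\begin{proof}
Suppose that the exponents of $u_k(z)$ are not in $\pm m+\Z$. By Lemma \ref{base}, and Lemma \ref{inherit} applied repeatedly with $B=\langle y\rangle$, we have $D_{k,\pi}(z)\ne0$ and $(k,z)\notin\Red(\pi)$. If $(k,s)\in\Red(\pi)$, this applies to $u_k(z)$ for $s<z<1-s$. It also applies to $u_l(t)$ for every neighbour $l$ and $0\le t<\half-s$.
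\end{proof}

For representations of Arthur type, the next statement is the theorem of \cite{HJLLZ}.

\begin{cor}\label{compl}
Let $\pi$ be unitary, and let $(k_i,t_i)\notin\Red(\pi)$ be points with $t_i>0$. Then $u_{k_1}(t_1)\times\dots\times u_{k_r}(t_r)\rtimes\pi$ is irreducible. It is unitary if and only if, for each $(k,s)\in\Red(\pi)$, the number of $i$ with $k_i=k$ and $t_i>s$ is even.
\end{cor}

\begin{proof}
By Lemma \ref{inherit} the module is irreducible and has the same reducibility points as $\pi$. They are removable and isolated. Lemma \ref{parity} gives their parities.
\end{proof}

Let $2m\in\Z$, and let $\delta$ be a discrete series module whose central character is given by the tableau $T_m(\mu)$ of \cite{Sl}. Its exponents lie in $m+\Z$, so all its reducibility points have $s=0$. By Slooten's theorem, $((a,1),0)$ is one of them exactly when a strip of length $a$ can be glued to $T_m(\mu)$. So for $0<t_i<\half$, the module $u_{a_1,1}(t_1)\times\dots\times u_{a_r,1}(t_r)\rtimes\delta$ is unitary if and only if each length which contributes to the $R$-group occurs an even number of times among the $a_i$.

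\begin{ex}
Let $m\ge1$, and consider the irreducible principal series $\pi=\langle\nu_1\rangle\times\dots\times\langle\nu_n\rangle\rtimes\one$, where the $\nu_i\in(0,1)$ are distinct and $\nu_i+\nu_j\ne1$ for all $i,j$. We only have to test $a+b\le3$. There are no reducibility points with $a+b=3$, by (S1) and Lemmas \ref{base} and \ref{inherit}.

For $k=(1,1)$, the zeroes of $D_{k,\pi}$ in $(0,1)$ are the numbers $1-\nu_j$, and they are simple. The reducibility points over $k$ are the $(k,1-\nu_i)$ with $\nu_i>\half$. They are isolated, and they are removable by (S3) and Lemma \ref{inherit}. So $\pi$ is unitary if and only if
\[ \#\{j\mid1-\nu_i<\nu_j<\nu_i\}\ \text{ is even whenever }\nu_i>\half.\]
For $m=1$ this is the interlacing condition found in \cite{Ba,LMT}.
\end{ex}

\end{document}
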